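\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\udelta}{\underline{\delta}}
\newcommand{\I}[1]{\langle #1\rangle}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Minimal volume entropy and the JSJ decomposition]{Minimal volume entropy of 2--dimensional groups and the JSJ decomposition}
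\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a one-ended 2--dimensional group with uniform uniform exponential growth, whose subexponentially growing subgroups are virtually abelian. We show that its minimal volume entropy satisfies $\omega(G)^2=-2\pi\chi(G)$ exactly when $G$ is assembled from compact surfaces and circles along cyclic subgroups. For all other such groups, $\omega(G)^2$ exceeds $-2\pi\chi(G)$ by an amount bounded below in terms of the growth constant alone. This gives a form of Katok's rigidity theorem for groups, and it contains the vanishing criterion of Bregman--Clay for one-ended groups as the case $\chi(G)=0$. The proof compares a random Voronoi decomposition of the universal cover with the JSJ decomposition of $G$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a finite connected simplicial complex with a piecewise Riemannian metric $g$. The exponential growth rate of the volume of balls in the universal cover $\tX$ is the \emph{volume entropy} $\ent(X,g)$. It equals the critical exponent of the series $\sum_{p\in\pi_1(X)}e^{-s\,d(x,px_0)}$. Following Gromov~\cite{Gro}, one removes the dependence on scale and then on the metric by setting
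\[ \omega(X,g)=\ent(X,g)\vol(X,g)^{1/\dim X},\qquad \omega(X)=\inf_g\omega(X,g). \]
For a group $G$ of finite type, Bregman--Clay~\cite{BC} define $\omega(G)$ as the infimum of $\omega(X)$ over the finite aspherical complexes with fundamental group $G$ whose dimension is the geometric dimension $\gd(G)$.

Exact values are rare. Katok~\cite{Kat} proved that a closed surface $\Sigma$ with $\chi(\Sigma)<0$ satisfies $\omega(\Sigma,g)^2\geq-2\pi\chi(\Sigma)$, with equality only in constant curvature. Besson--Courtois--Gallot~\cite{BCG} found the minimum for negatively curved locally symmetric manifolds. For graphs it was computed by Kapovich--Nagnibeda~\cite{KN}, Lim~\cite{Lim} and McMullen~\cite{McM}.

For other complexes, most of the work concerns whether the invariant is zero. Babenko--Sabourau~\cite{BS} gave criteria in terms of maps to complexes of lower dimension. Bregman--Clay used them to characterize vanishing for 2--dimensional groups under a growth hypothesis, and Haulmark--Schreve~\cite{HS} studied right-angled Artin groups of higher dimension. Balacheff--Pitsch~\cite{BP} obtained a universal lower bound for freely indecomposable 2--free groups of rank at least 3.

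In this paper we show that Katok's theorem and the criterion of Bregman--Clay are two cases of one rigidity phenomenon, which is governed by the JSJ decomposition.

\medskip\noindent{\it Graphs of surfaces.} A vertex of a graph of groups is a \emph{surface vertex} if its group is $\pi_1(\Sigma)$ for a compact surface with $\chi(\Sigma)<0$, and every incident edge group is conjugate into a boundary subgroup. Closed surfaces, non-orientable surfaces and pairs of pants are allowed. We call $G$ a \emph{graph of surfaces} if it is the fundamental group of a finite graph of groups with infinite cyclic edge groups, in which each vertex is a surface vertex or has group $\ZZ$, $\ZZ^2$ or the Klein bottle group $BS(1,-1)$.

As in~\cite{BC}, let $\udelta(G)$ be the infimum of the exponential growth rates (in logarithmic form) of the finite subsets of $G$ that generate subgroups of exponential growth. Write $b(G)$ for the first $L^2$--Betti number of $G$. If $\gd(G)=2$ and $G$ has finite type, then $b(G)\geq-\chi(G)$.

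\begin{theorem}\label{thm:main}
Let $G$ be the fundamental group of a finite aspherical 2--complex. Suppose that $G$ is one-ended, that $\udelta(G)>0$, and that each finitely generated subgroup of subexponential growth is trivial, $\ZZ$, $\ZZ^2$ or $BS(1,-1)$. The following are equivalent.
\begin{enumerate}
\item $\omega(G)^2=-2\pi\chi(G)$.
\item $G$ is a graph of surfaces.
\item In a cyclic JSJ decomposition of $G$, each vertex is a surface vertex or has virtually abelian group.
\end{enumerate}
If these conditions fail, then
\[ \omega(G)^2\geq2\pi b(G)+c_0\min\{1,\udelta(G)\}^2, \]
where $c_0>0$ is a universal constant.
\end{theorem}

The hypotheses on growth are those of~\cite[Theorem~1.3]{BC}. They hold for torsion-free hyperbolic groups~\cite{AL}, and for free-by-cyclic groups and 2--dimensional right-angled Artin groups~\cite{BC}. A graph of surfaces with $\chi(G)=0$ has no surface vertex, so for $\chi(G)=0$ we recover the splitting in the vanishing criterion of Bregman--Clay. For $\chi(G)<0$ the theorem computes $\omega(G)$ for all surface amalgams. These include the groups obtained by wrapping the boundary of a surface several times around a circle, which appear as examples in~\cite{BS}.

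\medskip\noindent{\it The cost of a rigid vertex.} Behind Theorem~\ref{thm:main} is an inequality that needs no hypothesis on growth or on asphericity. For a torsion-free, one-ended, finitely presented group $G$, let $\sigma(G)$ be the sum of $|\chi(\Sigma)|$ over the surface vertices of its cyclic JSJ decomposition. By the Mayer--Vietoris sequence, $b(G)-\sigma(G)$ is the sum of the first $L^2$--Betti numbers of the remaining vertex groups.

\begin{theorem}\label{thm:ineq}
Let $X$ be a finite connected 2--complex whose fundamental group $G$ is one-ended. Then $\omega(X)^2\geq2\pi b(G)$. If $G$ is torsion-free, then
\[ \omega(X)^2\geq2\pi\,\sigma(G)+\frac{7\pi}{3}\bigl(b(G)-\sigma(G)\bigr). \]
\end{theorem}

Thus only the surface vertices can contribute at Katok's rate $2\pi$. We do not expect $7\pi/3$ to be optimal. We do not compute $\omega(G)$ for any group that fails the conditions of Theorem~\ref{thm:main}, and we do not know whether the growth hypotheses can be dropped from that theorem.

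\medskip\noindent{\it Random walls.} We divide $\tX$ into random cells, one for each element of $G$. The expected number of points where three cells meet is at most $\omega(X,g)^2/\pi$ per fundamental domain, up to an arbitrarily small error. The walls between cells carry all of the first $L^2$--cohomology, and a count of dimensions shows that there are at least $2b(G)$ triple points. If the count is nearly sharp, then most walls join exactly two triple points. The two triangles containing these points have the same compactly supported cohomology class, up to sign. This can account for $L^2$--cohomology only if that class has a large stabilizer, and we show that such stabilizers are surface vertex groups. The part of $X$ that the surface vertices do not use then has small area, and it can be collapsed.

Several ingredients come from elsewhere. The random cells are the exponential clock partitions of Kleinberg--Tardos~\cite{KT} and Miller--Peng--Xu~\cite{MPX}. They are a discrete version of the Poisson--Voronoi tessellations studied in~\cite{DCELU} and applied to cost in~\cite{FMW}. The sharp constant comes from Hurwitz's Fourier series argument, which also underlies the 2--dimensional case of~\cite{BCG}. The link between invariant classes in $H^2(G;\RR G)$ and surfaces goes back to Farrell~\cite{Far} and Bowditch~\cite{Bow}. Sorting triples by their median in a tree is the standard device for proving additivity of simplicial volume. The final collapse is a relative form of the arguments in~\cite{BS,BC}.

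\subsection{Outline of paper} Section~\ref{sec:jsj} describes the stabilizers of second cohomology classes. Section~\ref{sec:walls} contains the dimension count. In Section~\ref{sec:voronoi} we construct the random walls and prove Theorem~\ref{thm:ineq}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gap}.

\section{Surface vertices and second cohomology}\label{sec:jsj}

In this section $G$ is finitely presented, torsion-free and one-ended. We assume that $G$ is not virtually $\ZZ^2$, since in that case $b(G)=\sigma(G)=0$ and $G$ is a graph of surfaces. Cochains have real coefficients.

\subsection{The JSJ tree}
Let $T$ be a minimal JSJ tree of $G$ over cyclic subgroups~\cite{RS,GL2}. Its edge stabilizers are infinite cyclic and its vertex stabilizers are finitely presented. A vertex that is not a surface vertex has a stabilizer that is virtually $\ZZ^2$ or \emph{rigid}, that is, elliptic in every splitting of $G$ over a cyclic subgroup.

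We insert a vertex with cyclic group for each boundary component of each surface. The edges at a surface vertex $v$ then correspond bijectively to the boundary lines of $\tS_v$, and their stabilizers are the boundary subgroups. Here we use that, by one-endedness, every boundary component meets an edge. The result is still a JSJ tree.

Let $Y$ be a corresponding finite graph of spaces. It has a surface for each surface vertex, a finite 2--complex for each other vertex, and an annulus with a product cell structure for each edge. So $\tY$ is a union of vertex spaces $\tY_v$ and strips $S_e$.

Fix a vertex $v_0$ of $T$. For an edge $e$, let $Z_e$ be the set of $p\in G$ such that $pv_0$ lies on a chosen side of $e$. For a subgroup $C$, a subset of $G$ is \emph{$C$--finite} if it lies in finitely many $C$--orbits. It is \emph{$C$--almost invariant} if it is $C$--invariant and differs from each of its right translates by a $C$--finite set. We use the following theorem of Dunwoody--Swenson~\cite{DS} and Scott--Swarup~\cite{SS}, in the form given by Guirardel--Levitt.

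\begin{theorem}[{\cite[Theorem~4.2]{GL1}}]\label{thm:ai}
Let $C\leq G$ be infinite cyclic and let $A\subset G$ be $C$--almost invariant. Then either a finite index subgroup of $C$ is a non-peripheral subgroup of a surface vertex group, or $A$ differs by a $C$--finite set from a Boolean combination of sets $Z_e$ with $G_e$ commensurable to $C$.
\end{theorem}

\subsection{Stabilizers of classes}
Let $X$ be a finite 2--complex with $\pi_1(X)=G$. For a nonzero class $c\in H^2_c(\tX)$, put
\[ G_c=\{\gamma\in G\mid\gamma c=\pm c\}. \]
If $G_c$ is nontrivial, then $c$ has representatives supported far from any given finite set, so it vanishes on all finite 2--cycles. The classes with this property form the submodule $H^2(G;\RR G)$, which does not depend on $X$. We may therefore study such classes in $\tY$.

For a surface vertex $v$, let $c_v$ be the class of an oriented 2--cell of $\tS_v$. The line $\RR c_v$ is the image of $H^2_c(\tS_v,\partial\tS_v)=\RR$, and $G_v$ preserves $\pm c_v$. For an edge $e$, let $c_e$ be the class of an oriented 2--cell of $S_e$. The pair $(\tY,\bigsqcup_v\tY_v)$ gives an exact sequence
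\begin{equation}\label{eq:mv}
\bigoplus_vH^1_c(\tY_v)\xrightarrow{\ \rho\ }\bigoplus_e\RR\xrightarrow{\ \kappa\ }H^2_c(\tY).
\end{equation}
Here $\kappa(u)=\sum u_ec_e$, and the $e$--coordinate of $\rho(a)$ is the difference of the values of $a$ on the two lines bounding $S_e$.

\begin{lemma}\label{lem:element}
Let $c\neq0$ and $1\neq\gamma\in G_c$. Then one of the following holds.
\begin{enumerate}
\item A power of $\gamma$ is non-peripheral in a surface vertex group $G_v$, and $c\in\RR c_v$.
\item $c=\kappa(u)$, where $u$ is supported on edges with $G_e$ commensurable to $\I\gamma$.
\end{enumerate}
In either case $\gamma$ is elliptic in $T$.
\end{lemma}

\begin{proof}
We may replace $\gamma$ by a power at any stage, so assume that $\gamma c=c$.

Suppose that $\gamma$ is non-peripheral in a surface vertex group $G_v$. Let $B_i$ be the closures of the components of $\tY-\tS_v$. The image of $c$ in $\bigoplus_iH^2_c(B_i)$ is $\gamma$--invariant, and $\gamma$ permutes the $B_i$ with no finite orbit. So this image is zero, and $c$ comes from $H^2_c(\tS_v,\partial\tS_v)$. This is (1).

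Now suppose that no power of $\gamma$ is of this kind. Choose finitely supported cochains $\hat c$ and $a$ such that $\hat c$ represents $c$ and $\delta a=(\gamma-1)\hat c$. The locally finite sum $\sum_{i\in\ZZ}\gamma^ia$ is a cocycle, so it equals $\delta\phi$ for a function $\phi$ on the vertices. Passing to $\gamma^k$ replaces $a$ by $a+\dots+\gamma^{k-1}a$ and does not change $\phi$.

Choose a connected $\I\gamma$--cocompact subcomplex $K$ containing the support of $\delta\phi$. Its complementary components in the 1--skeleton fall into finitely many orbits. We add to $K$ those that stay within bounded distance of it. Each remaining component has a nontrivial stabilizer in $\I\gamma$, since otherwise a finite set would separate it from $K$ and $G$ would have more than one end. So there are finitely many of them, and we may assume that each is $\gamma$--invariant. There is at least one, and $\phi$ is constant on each. Hence the constant function $\gamma\phi-\phi$ is zero.

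Each component defines a $\I\gamma$--almost invariant set, and we apply Theorem~\ref{thm:ai} to these sets. Let $1_e$ be the indicator function of one side of $S_e$. The indicator function of a Boolean combination of half-trees is a linear combination of $1$ and indicator functions of those half-trees. After passing to a power we get
\[ \phi=\lambda+\sum_eu_e1_e+\sum_{i\in\ZZ}\gamma^i\phi_0, \]
where $\lambda$ is a constant, $\phi_0$ has finite support, and the first sum is over finitely many edges fixed by $\gamma$.

Let $a_e$ be the part of $\delta1_e$ in one period of $\gamma$ on $S_e$. Then $\delta1_e=\sum_i\gamma^ia_e$ and $\delta a_e=\pm(\gamma-1)\hat c_e$ for a 2--cell $\hat c_e$ of $S_e$. The $\I\gamma$--translates of $a-\sum u_ea_e-\delta\phi_0$ sum to zero, so this cochain is $(\gamma-1)a'$ with $a'$ finitely supported. Applying $\delta$ shows that $\hat c-\sum\pm u_e\hat c_e-\delta a'$ is $\gamma$--invariant. As it is finitely supported, it is zero. This is (2).

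Finally, $u\neq0$ in case (2). So in both cases a power of $\gamma$ is elliptic, and therefore so is $\gamma$.
\end{proof}

\begin{proposition}\label{prop:stab}
Let $0\neq c\in H^2_c(\tX)$. Then either $b(G_c)=0$, or $c\in\RR c_v$ and $G_c=G_v$ for a surface vertex $v$.
\end{proposition}

\begin{proof}
Suppose that case (1) of Lemma~\ref{lem:element} occurs for some element. Then $G_v\leq G_c$. A non-peripheral element $q\in G_v$ fixes only $v$. If $\gamma\in G_c-G_v$, then $q$ and $\gamma q\gamma^{-1}$ have disjoint fixed sets, so their product is a hyperbolic element of $G_c$. The lemma excludes this, so $G_c=G_v$.

Suppose then that case (2) holds for all nontrivial elements of $G_c$. We claim that the cyclic subgroups they generate are all commensurable. Given this, $G_c$ is trivial or commensurates an infinite cyclic subgroup, and $b(G_c)=0$ by~\cite[Theorem~5.6]{PT}.

Assume that $\gamma_1,\gamma_2\in G_c$ generate non-commensurable infinite cyclic subgroups. All elements of $F=\I{\gamma_1,\gamma_2}$ are elliptic, so $F$ fixes a vertex $v$. Given $1\neq\gamma\in F$, choose $\gamma'\in\{\gamma_1,\gamma_2\}$ not commensurable to $\gamma$. Write $c=\kappa(u)=\kappa(u')$ using case (2) for $\gamma$ and for $\gamma'$. By \eqref{eq:mv} we have $u-u'=\rho(a)$ for some $a=(a_w)$.

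Let $E_\gamma$ be the set of edges at $v$ whose stabilizers are commensurable to $\I\gamma$. Let $B$ be the union of the branches of $T-\{v\}$ that start with these edges. A power of $\gamma$ fixes the path from $v$ to any edge in the support of $u$. So $u$ is supported in $B$, and likewise $u'$ is supported outside $B$. If $a_v$ vanished on the boundary line of $S_e$ for every $e\in E_\gamma$, we would have $u=\rho(a|_B)$ and hence $c=0$. So $a_v$ is nonzero on such a line.

It follows that $H^1(G_v;\RR G_v)$ restricts nontrivially to $\I\gamma$. Thus $\gamma$ lies in no one-ended subgroup of $G_v$. Let $S$ be a Grushko tree of $G_v$, with trivial edge stabilizers and with vertex stabilizers trivial or one-ended. We have shown that every nontrivial $\gamma\in F$ is hyperbolic in $S$, and that its axis is the axis of $G_e$ for an edge $e$ of $T$ at $v$.

There are finitely many $G_v$--orbits of such axes. Each is cocompact under its stabilizer, and $G_v$ acts freely on the edges of $S$. Hence each edge of $S$ lies on only finitely many of them. On the other hand, $F$ is a nonabelian free group acting freely on $S$, so its elements have infinitely many $F$--orbits of axes. Each orbit meets a fixed finite fundamental domain of the minimal subtree of $F$. Some edge then lies on infinitely many of these axes, which is a contradiction.
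\end{proof}

\section{Counting walls}\label{sec:walls}

In this section $X$ is a finite 2--complex and $G=\pi_1(X)$ is one-ended, so that $H^0_c(\tX)=H^1_c(\tX)=0$. We bound the number of triple points in a random system of walls from below.

\subsection{Dimensions}
We use standard facts about von Neumann dimension; see~\cite{Gab} and~\cite[Chapters~6 and~8]{Luck}. Let $G$ act freely on a probability space $\Omega$, preserving the measure. Let $\calU$ be the algebra of operators affiliated to $L^\infty(\Omega)\rtimes G$. Modules over $\calU$ have a dimension that is additive on exact sequences and is unchanged when $\Omega$ is replaced by an extension.

A \emph{random $G$--set} $I$ is a measurable, equivariant family of countable sets indexed by $\Omega$, with an equivariant map to $G$ called the location. Its \emph{density} $|I|$ is the expected number of elements located at the identity. By mass transport, the density does not depend on the location map.

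If $|I|<\infty$, then $I$ defines a projective $\calU$--module $\calU[I]$ of dimension $|I|$. An equivariant measurable rule that sends each element of $I$ to a finite linear combination of elements of $J$ induces a map $\calU[I]\to\calU[J]$. Indeed, such a rule is bounded on subsets of $I$ of nearly full density. This construction respects composition, and the adjoint is given by the transposed matrix whenever that is also of this form. The rank of the map is the expected sum, over the elements of $J$ located at the identity, of the diagonal entries of the projection onto its closed image in $\ell^2(J)$.

The vertices, edges and triangles of $\tX$ give a cochain complex of $\calU$--modules. Its first cohomology $\calH$ has dimension $b(G)$.

\begin{definition}
A \emph{wall system} consists of random $G$--sets $W$ of \emph{walls} and $P$ of \emph{points}, both of finite density, with the following equivariant measurable data.
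\begin{enumerate}
\item Numbers $D(x,w)\in\{0,\pm1\}$ for $x\in P$ and $w\in W$. We say that $x$ lies on $w$ if $D(x,w)\neq0$. Each point lies on exactly three walls, and each wall has finitely many points.
\item An oriented triangle $\tau(x)$ of $\tX$ for each point, and a cochain $\alpha_w\in C^1_c(\tX)$ for each wall, such that $\delta\alpha_w=\sum_xD(x,w)\,\tau(x)$.
\end{enumerate}
We obtain maps $D\colon\calU[W]\to\calU[P]$ and $\Phi\colon\ker D\to\calH$, where $\Phi(\theta)=[\alpha(\theta)]$. The \emph{rank} of the system is $\dim\im\Phi$.
\end{definition}

\subsection{Walls with two points}
Let $W_2$ be the set of walls that have exactly two points.

\begin{lemma}\label{lem:two}
If $G$ is torsion-free, then $\dim\Phi(\ker D\cap\calU[W_2])\leq\sigma(G)$.
\end{lemma}

\begin{proof}
We may assume that $G$ is not virtually $\ZZ^2$, since otherwise $\calH=0$. Let $c(x)\in H^2_c(\tX)$ be the class of $\tau(x)$. The two points of a wall in $W_2$ have the same class up to sign. By Proposition~\ref{prop:stab} we can divide the points into finitely many types, and to each type we attach an $\RR G$--module $N$ mapping to $H^2_c(\tX)$:
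\begin{itemize}
\item the class is zero, and $N=0$;
\item the class lies in the orbit of $\pm c$ with $b(G_c)=0$, and $N=\operatorname{Ind}_{G_c}^G\RR c$;
\item the class is a nonzero multiple of a translate of $c_v$, its stabilizer is the corresponding conjugate of $G_v$, and $N=\operatorname{Ind}_{G_v}^G\RR c_v$.
\end{itemize}
The module $\ker D\cap\calU[W_2]$ is a direct sum over the types. It suffices to show that the image of each summand has dimension at most $\dim\operatorname{Tor}_1(\calU,N)$. This number is $0$ for the first two kinds of type and $|\chi(\Sigma_v)|$ for the third, because twisting by a sign character does not change $L^2$--Betti numbers.

Fix a type and a free resolution $F_*\to N$ with $F_0$ finitely generated. Since $H^0_c(\tX)=H^1_c(\tX)=0$, there is a chain map $f\colon F_*\to C_c^{2-*}(\tX)$ over $N\to H^2_c(\tX)$. Each point $x$ of this type determines $\hat x\in N$, namely $c(x)$ placed in its own summand. For a wall $w\in W_2$ of this type we have $\sum_xD(x,w)\hat x=0$. So we can choose, equivariantly and measurably,
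\begin{itemize}
\item $j_0(x)\in F_0$ mapping to $\hat x$;
\item $j_1(w)\in F_1$ with $\partial j_1(w)=j_0(Dw)$;
\item $k(x)\in C^1_c(\tX)$ with $\delta k(x)=\tau(x)-fj_0(x)$.
\end{itemize}
Then $\alpha_w-fj_1(w)-k(Dw)$ is a finitely supported cocycle, and hence the coboundary of a finitely supported function. If $D\theta=0$, it follows that $j_1(\theta)$ is a cycle and that $\Phi(\theta)=[fj_1(\theta)]$. So $\Phi$ factors through $\operatorname{Tor}_1(\calU,N)$ on this summand.

If $F_1$ has infinite rank, we apply this to the walls with $j_1(w)$ in a fixed finitely generated summand of $F_1$. The omitted walls have arbitrarily small density, so the bound on the dimension is unaffected.
\end{proof}

\subsection{The count}

\begin{proposition}\label{prop:count}
A wall system of rank $\beta$ satisfies $|P|\geq2\beta$. If $G$ is torsion-free, then
\[ |P|\geq2\beta+\tfrac13\bigl(\beta-\sigma(G)\bigr). \]
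\end{proposition}

\begin{proof}
\emph{Choosing a basis.} Let $V\subset\ell^2(P)$ be the closed span of the vectors $Dw$, and let $\Pi$ be the projection onto $V$. After extending $\Omega$, let $B\subset P$ be a sample of the determinantal measure with kernel $\Pi$~\cite{Lyo}. A point $x$ lies in $B$ with probability $\Pi(x,x)$, so $|B|$ is the rank of $D$ and $\dim\ker D=|W|-|B|$. A finite set $S$ misses $B$ with probability $\det(1-\Pi)_{S\times S}$, which is zero if $S$ supports a nonzero vector of $V$. So almost surely:
\begin{equation}\label{eq:basis}
\text{if $\theta$ is finitely supported and $D\theta$ vanishes on $B$, then $D\theta=0$.}
\end{equation}

\emph{Collapsing.} Put $W^0=W$ and $B^0=B$. Call $w\in W^j$ \emph{free} if it has exactly one point in $B^j$. To form $B^{j+1}$ and $W^{j+1}$, remove every point of $B^j$ that lies on a free wall, together with one free wall through each removed point. Then $|W^j|-|B^j|=\dim\ker D$ for all $j$, and the three walls through a point of $B^j$ belong to $W^j$. The density $n_j$ of free walls is at most $3(|B^j|-|B^{j+1}|)$, so $n_j\to0$.

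Fix $j$, and let $d(w)$ be the number of points of $B^j$ on $w\in W^j$. Write $t=|B^j|$ and $m=|P|-t$. Let $e$ be the density of the walls with $d(w)\geq3$, each counted with weight $d(w)-2$. Counting incidences shows that the walls with $d(w)\geq1$ have density $(3t-e+n_j)/2$. If $W_0$ denotes the set of walls in $W^j$ with $d(w)=0$, then
\begin{equation}\label{eq:ker}
\dim\ker D-|W_0|=\tfrac12(t-e+n_j).
\end{equation}

Let $w\in W_0$. Its points in $B$ have all been removed. Cancel them by adding multiples of the removed walls, starting with the latest stage. This terminates, because the other points of $B$ on a removed wall were removed at earlier stages. We obtain a finitely supported vector $\theta_w$, equal to $w$ plus a combination of removed walls, with $D\theta_w$ vanishing on $B$. By \eqref{eq:basis}, $\alpha(\theta_w)$ is a finitely supported cocycle, so it is a coboundary. The vectors $\theta_w$ therefore span a submodule of $\ker\Phi$ of dimension $|W_0|$.

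Let $R$ be the set of walls in $W_2$ whose two points lie in $B^j$, and put $K=\ker D\cap\calU[R]$. Comparing coordinates in $W_0$, we see that $K$ meets the span of the $\theta_w$ trivially. So \eqref{eq:ker} gives
\begin{equation}\label{eq:beta}
2\beta\leq t-e+n_j-2\dim(K\cap\ker\Phi).
\end{equation}
In particular,
\begin{equation}\label{eq:defect}
m+e\leq|P|-2\beta+n_j.
\end{equation}
Letting $j\to\infty$ proves the first inequality.

\emph{The torsion-free case.} Let $\iota$ be the density of the incidences between points of $B^j$ and walls outside $R$. Walls with $d=1$ contribute $n_j$. Walls with $d\geq3$ contribute at most $3e$. A wall outside $R$ with $d=2$ has a point in $P-B^j$, so these walls contribute at most $6m$. Thus $\iota\leq n_j+3e+6m$.

We have $2|R|=3t-\iota$, and $D$ maps $\calU[R]$ into $\calU[B^j]$. Hence $2\dim K\geq t-\iota$. By Lemma~\ref{lem:two}, $2\dim(K\cap\ker\Phi)\geq t-\iota-2\sigma(G)$. Inserting this in \eqref{eq:beta} and using \eqref{eq:defect}, we find
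\[ 2\bigl(\beta-\sigma(G)\bigr)\leq\iota-e+n_j\leq2e+6m+2n_j\leq6(|P|-2\beta)+8n_j. \]
Letting $j\to\infty$ completes the proof.
\end{proof}

\section{Random Voronoi decompositions}\label{sec:voronoi}

In this section we build two wall systems from a metric on $X$. The first carries all of $\calH$. The second carries the part that comes from the surface vertices.

\subsection{Random triangles in a disk}
For points of the Euclidean plane, put $J(\zeta_0,\zeta_1,\zeta_2)=|\det(\zeta_1-\zeta_0,\zeta_2-\zeta_0)|$.

\begin{lemma}\label{lem:disk}
Let $\zeta_0,\zeta_1,\zeta_2$ be independent points of the closed unit disk with a common law $\nu$.
\begin{enumerate}
\item $\EE J\leq3/\pi$, with equality only if $\nu$ is the uniform measure on the circle.
\item There is a universal $\eta>0$ such that $\EE[J\,1_{A^c}]\leq3/\pi-\eta$ for every event $A$ of probability at least $1/100$.
\end{enumerate}
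\end{lemma}

\begin{proof}
First suppose that $\nu$ lives on the circle. Write it as the law of $\zeta(t)=\sum_ka_ke^{2\pi ikt}$, where $t$ is uniform in $\RR/\ZZ$ and $\zeta$ goes weakly monotonically once around the circle. If $o=\pm1$ is the cyclic orientation of $(t_0,t_1,t_2)$, then
\[ J=o\cdot\bigl(\det(\zeta_0,\zeta_1)+\det(\zeta_1,\zeta_2)+\det(\zeta_2,\zeta_0)\bigr). \]
Put $u=t_1-t_0\in(0,1)$. The mean of $o$ over $t_2$ is $1-2u$. The mean of $\det(\zeta_0,\zeta_1)$ over $t_0$, with $u$ fixed, is $\sum_k|a_k|^2\sin2\pi ku$. Therefore
\[ \EE J=3\sum_k|a_k|^2\int_0^1(1-2u)\sin2\pi ku\,du=\frac3\pi\sum_{k\neq0}\frac{|a_k|^2}{k}\leq\frac3\pi, \]
since $\sum|a_k|^2=1$. Equality forces $|a_1|=1$, so that $\nu$ is uniform.

In general, $J$ is convex in each variable. Replacing each point by a sample of its harmonic measure on the circle therefore does not decrease $\EE J$. If equality holds, the new law is uniform. Replace the first variable last. When the other two are uniform on the circle, Jensen's inequality is strict at every interior point, so $\nu$ already lived on the circle. This proves (1).

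If (2) failed, there would be laws $\nu_n$ and events $A_n$ of probability at least $1/100$ with $\EE J\to3/\pi$ and $\EE[J1_{A_n}]\to0$. By (1) and compactness, $\nu_n$ converges weakly to the uniform measure, for which $J>0$ almost surely. So there is an $\epsilon>0$ such that $J\leq\epsilon$ has probability less than $1/200$ for all large $n$. Then $\EE[J1_{A_n}]\geq\epsilon/200$, a contradiction.
\end{proof}

\subsection{The construction}
Let $(X,g)$ be a finite piecewise Riemannian 2--complex with one-ended fundamental group $G$. Fix a vertex $x_0\in\tX$ and a number $s>\ent(X,g)$. We call the elements of $G$ \emph{sites}. For $x\in\tX$, let $\mu_x$ be the probability measure on $G$ with $\mu_x(p)$ proportional to $e^{-s\,d(x,px_0)}$.

For almost every $x$ in a triangle, the gradients $\zeta_p$ of the functions $d(\cdot,px_0)$ all exist at $x$ and lie in the unit disk. Write $\EE_x$ for the expectation over three independent sites $p,q,r$ with law $\mu_x$, and write $J=J(\zeta_p,\zeta_q,\zeta_r)$. By Lemma~\ref{lem:disk},
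\begin{equation}\label{eq:t}
t:=\frac{s^2}3\int_X\EE_x[J]\,d\!\area\ \leq\ \frac{s^2}{\pi}\area(X,g).
\end{equation}

\begin{proposition}\label{prop:first}
There are wall systems of rank $b(G)$, on subdivisions of $X$, whose densities of points converge to $t$.
\end{proposition}

\begin{proof}
Divide each triangle of $X$ into $k^2$ triangles in the standard way. Let $d_p$ be the piecewise affine interpolation of $d(\cdot,px_0)$ on this subdivision, and put $w_p=e^{-sd_p}$. The gradients of the $d_p$ are bounded independently of $k$ and $p$, and converge almost everywhere to $\zeta_p$ as $k\to\infty$.

Let $(\xi_p)_{p\in G}$ be independent exponential random variables of mean 1, and let $\Omega$ be the space of their values. The \emph{cell} of $p$ is the set where $\xi_p/w_p$ is minimal among all sites. It meets each triangle in a convex polygon.

We first record some finiteness properties. Each $w_p$ varies by a bounded factor on a triangle $\tau$; write $w_p(\tau)$ for its maximum there. Comparing $\xi_p$ and $\xi_q$ with the variable of a nearby third site gives
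\begin{equation}\label{eq:prob}
\begin{aligned}
\Pr(\text{the cell of $p$ meets $\tau$})&\leq Cw_p(\tau),\\
\Pr(\text{the cells of $p$ and $q$ both meet $\tau$})&\leq Cw_p(\tau)w_q(\tau)
\end{aligned}
\end{equation}
for $p\neq q$. Since $s>\ent(X,g)$, almost surely each cell is bounded and each triangle meets finitely many cells. Also, almost surely no two cells meet at a vertex, no three meet on an edge, no four meet at a point, and three cells meet only at isolated points, in general position.

Let $P$ be the set of points where three cells meet, and let $\tau(x)$ be the triangle containing $x$, oriented equivariantly. Let $W$ be the set of pairs $(p,q)$ whose cells meet, ordered so that $\xi_p<\xi_q$. By \eqref{eq:prob}, $W$ has finite density, even if $(p,q)$ is counted with weight $d(px_0,qx_0)$.

For $w=(p,q)$, let $\alpha_w$ count with sign the passages of an oriented edge from the cell of $p$ to the cell of $q$. If these cells meet at $x\in P$, put $D(x,w)=1$ if $q$ follows $p$ in the positive direction around $x$, and $D(x,w)=-1$ otherwise. Then $\delta\alpha_w=\sum_xD(x,w)\tau(x)$.

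Next we compute $|P|$. The cells of $p,q,r$ meet at $x$ exactly when $(\xi_p,\xi_q,\xi_r)=u\,(w_p,w_q,w_r)(x)$ for some $u>0$ and $\xi_{p'}\geq uw_{p'}(x)$ for all other sites $p'$. The Jacobian of $(x,u)\mapsto u\,(w_p,w_q,w_r)(x)$ is $s^2u^2w_pw_qw_r\,J(\nabla d_p,\nabla d_q,\nabla d_r)$. Put $Z=\sum_pw_p$. By the change of variables formula, such points have intensity
\[ s^2w_pw_qw_r\,J\int_0^\infty u^2e^{-uZ}\,du=2s^2\,\frac{w_pw_qw_r}{Z^3}\,J. \]
Summing over unordered triples gives $s^2/3$ times the expectation of $J(\nabla d_p,\nabla d_q,\nabla d_r)$ for the law $w_p/Z$. So $|P|$ is finite, and $|P|\to t$ as $k\to\infty$ by bounded convergence.

It remains to compute the rank. Choose equivariantly an edge path $\ell_w$ from $px_0$ to $qx_0$ for each wall $w=(p,q)$. For each vertex $y$, choose a path $\ell_y$ from $y$ to $px_0$, where $y$ is in the cell of $p$. Given a cocycle $z$ with coefficients in $\calU$, put $\theta(w)=z(\ell_w)$ and $\phi(y)=z(\ell_y)$. Formally, we apply the adjoints of $w\mapsto\ell_w$ and $y\mapsto\ell_y$. For each point $x$, the chain $\sum_wD(x,w)\ell_w$ is a cycle. For each edge $\varepsilon$, the chain $\sum_w\alpha_w(\varepsilon)\ell_w-\varepsilon-\ell_{\partial\varepsilon}$ is a cycle. These cycles bound in $\tX$. Hence $D\theta=0$ and $\alpha(\theta)=z+\delta\phi$, and so $\Phi$ is onto.
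\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Propositions~\ref{prop:count} and~\ref{prop:first} give $t\geq2b(G)$. In the torsion-free case they give $t\geq2b(G)+\frac13(b(G)-\sigma(G))$. Now use \eqref{eq:t} and let $s$ decrease to $\ent(X,g)$.
\end{proof}

\subsection{Medians}
Assume now that $G$ is as in Section~\ref{sec:jsj} and that $v_0$ is not a surface vertex. Attach each site $p$ to $T$ as a leaf at $pv_0$. A \emph{direction} at a vertex $v$ of $T$ is an edge of the enlarged tree at $v$. Three distinct sites lie in three distinct directions at exactly one vertex, their \emph{median}. Let $\mathcal S$ be the event that three sites are distinct and their median is a surface vertex.

\begin{proposition}\label{prop:second}
We have $\displaystyle\frac{s^2}3\int_X\EE_x[J\,1_{\mathcal S}]\,d\!\area\geq2\sigma(G)$.
\end{proposition}

\begin{proof}
Start with the system $(W,P)$ constructed above. Let $P'\subset P$ consist of the points whose three sites satisfy $\mathcal S$. The computation of $|P|$ shows that $|P'|$ converges to the left hand side as $k\to\infty$.

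Let $v$ be a surface vertex and let $e,e'$ be distinct directions at $v$. The \emph{constituents} of $(v,\{e,e'\})$ are the walls of $W$ that have one site in each of these directions. Let $W'$ be the set of those $(v,\{e,e'\})$ that have a constituent. A wall $(p,q)$ is a constituent at no more than $d_T(pv_0,qv_0)$ vertices, and this weight has finite density. Distinct boundary lines of $\tS_v$ have no common nontrivial stabilizer, so $G$ acts freely on the set of all $(v,\{e,e'\})$. By mass transport, each element of $W'$ has finitely many constituents, and $W'$ is a random $G$--set of finite density.

Order each pair $e,e'$ equivariantly, and let $\alpha'_{(v,e,e')}$ be the sum of the $\alpha_w$ over the constituents, each oriented from $e$ to $e'$. In its coboundary, a point with two sites in the same direction at $v$ cancels. What remains are the points with median $v$ that have sites in both directions $e$ and $e'$. Thus $(W',P')$ is a wall system.

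We show that its rank is at least $\sigma(G)$. Let $\Sigma\subset Y$ be the union of the surfaces. Circles are $L^2$--acyclic, so the composition
\[ H^1(\Sigma,\partial\Sigma;\calU)\to H^1(Y;\calU)\to H^1(\Sigma;\calU) \]
is an isomorphism of modules of dimension $\sigma(G)$. Let $z$ be a cocycle of $(\Sigma,\partial\Sigma)$, extended by zero to $Y$. Let $\theta'(v,e,e')$ be the value of $z$ on a path in $\tS_v$ from the boundary line of $e$ to that of $e'$. This does not depend on the path, and $\theta'$ is in the kernel of the incidence map of $(W',P')$.

Pull $z$ back by a cellular map $X\to Y$ that induces the identity on $G$ and whose lift sends $x_0$ into $\tY_{v_0}$. Let $\theta$ be the vector associated to this pullback in the proof of Proposition~\ref{prop:first}. Then $\theta(p,q)$ is the sum of the values of $\theta'$ at the surface vertices between $pv_0$ and $qv_0$. So $\alpha'(\theta')=\alpha(\theta)$, which represents the class of the pullback of $z$. Hence the rank is at least $\sigma(G)$, and Proposition~\ref{prop:count} gives $|P'|\geq2\sigma(G)$.
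\end{proof}

\section{Equality and the gap}\label{sec:gap}

In this section we prove Theorem~\ref{thm:main}. We first show that a rigid vertex of exponential growth needs a definite amount of area beyond that used by the surfaces. We then construct nearly optimal metrics for graphs of surfaces.

\subsection{Rigid vertices need area}
We use the following consequence of the width theorem of Liokumovich--Lishak--Nabutovsky--Rotman~\cite{LLNR}; see also Papasoglu~\cite{Pap}.

\begin{theorem}\label{thm:width}
There is an $\epsilon_0>0$ with the following property. If a compact metric space has 2--dimensional Hausdorff measure less than $\epsilon_0r^2$, then it has an open cover of multiplicity at most $2$ by sets of diameter less than $r$.
\end{theorem}

\begin{proposition}\label{prop:rigid}
Let $G$ satisfy the hypotheses of Theorem~\ref{thm:main}. Suppose that some vertex $v$ of $T$ is not a surface vertex and that $H=G_v$ has exponential growth. Then every finite 2--complex $X$ with fundamental group $G$ satisfies
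\[ \omega(X)^2\geq2\pi\sigma(G)+c_1\min\{1,\udelta(G)\}^2, \]
where $c_1>0$ is universal.
\end{proposition}

\begin{proof}
Note that $H$ is rigid. Fix $g$ and $s>\ent(X,g)$, and keep the notation of Section~\ref{sec:voronoi}. Call a group \emph{elementary} if it is trivial, $\ZZ$, $\ZZ^2$ or $BS(1,-1)$. Subgroups of elementary groups are elementary.

Let $m_1(x)\geq m_2(x)$ be the two largest $\mu_x$--masses of directions at $v$. For any set $A$ of sites, $|d\mu_x(A)|\leq2s\,\mu_x(A)(1-\mu_x(A))\leq s/2$. So $m_1$ and $m_1+m_2$ are $H$--invariant and $s/2$--Lipschitz. Define
\[ U=\{x\in\tX\mid m_1\leq0.7,\ m_1+m_2\leq0.95\},\qquad r=\tfrac1{300}\min\{1,\udelta(G)\}. \]

Choose $\rho$ so that for every $x$, the sites $p$ with $d(x,px_0)\leq\rho$ have mass greater than $0.9$. Suppose that two such sites $p,q$ lie in different directions at $v$. Then $p^{-1}v$ lies on the segment $[v_0,p^{-1}qv_0]$, and $p^{-1}q$ lies in a fixed finite set. So $p$ lies in one of finitely many cosets of $H$. Hence $m_1>0.9$ outside an $H$--cocompact set. In particular $U/H$ is compact.

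We claim that
\begin{equation}\label{eq:claim}
2s^2\area(U/H)\geq\epsilon_0r^2.
\end{equation}
Let us first deduce the proposition. At a point of $U$, three random sites have median $v$ with probability at least $(1-m_1)(1-m_1-m_2)>1/100$. These events are disjoint for different translates of $v$, so the map $U/H\to X$ is at most $100$--to--one. They are also disjoint from $\mathcal S$. By Lemma~\ref{lem:disk} and Proposition~\ref{prop:second},
\[ 2\sigma(G)\leq\frac{s^2}\pi\area(X,g)-\frac{\eta s^2}{300}\area(U/H)\leq\frac{s^2}\pi\area(X,g)-\frac{\eta\epsilon_0r^2}{600}. \]
Letting $s$ decrease to $\ent(X,g)$ gives the result.

Suppose now that \eqref{eq:claim} fails. We will construct a splitting that contradicts the rigidity of $H$.

\emph{A degenerate metric.} Take a fine standard subdivision of $X$. Let $U'$ be the union of the closed simplices of $\tX$ that meet $U$, and let $f$ be the piecewise affine interpolation of $\min\{m_1,0.7\}$. We may assume that $f$ is within $0.01$ of this function. Measure piecewise linear paths with the $H$--invariant tensor
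\[ g'=1_{U'}\,s^2g+df^2, \]
and let $Z$ be the metric quotient of $\tX/H$ for the resulting pseudo-metric.

The tensor $g'$ vanishes outside an $H$--cocompact subcomplex $L$, which we take to be connected and to contain the set where $m_1\leq0.9$. So $Z$ is compact. A simplex outside $U'$ has as its image in $Z$ a Lipschitz image of an interval. As the mesh tends to zero, the upper limit of the $g'$--area of $U'/H$ is at most $2s^2\area(U/H)$, by bounded convergence of the gradients of $f$. So for a fine subdivision, Theorem~\ref{thm:width} applies to $Z$.

Pull the resulting cover back to $\tX$ and pass to connected components. The nerve $S$ of this cover is a graph on which $H$ acts without inversions. It is a tree, because $\tX$ is simply connected and the sets of the cover are open and connected.

\emph{Vertex stabilizers of $S$ are elementary.} Let $O$ be a member of the cover and let $x\in O$. Cut a loop in the image of $O$ in $\tX/H$ into short arcs, and join their endpoints to the image of $x$ by paths of $g'$--length less than $r$. This shows that the stabilizer of $O$ lies in the group $E$ generated by those $\gamma\in H$ for which $x$ is joined to $\gamma x$ by a path of $g'$--length less than $3r\leq0.01$. Along such a path $\min\{m_1,0.7\}$ changes by at most $0.03$. There are three cases.
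\begin{enumerate}
\item Suppose that $m_1(x)>0.6$. Then $m_1>1/2$ along the path, so the heaviest direction does not change. Hence $E$ fixes a direction at $v$, and it is cyclic or trivial.
\end{enumerate}
In the other two cases $m_1\leq0.63$ along the path. The path is then in $U$ whenever $m_1+m_2\leq0.95$, so $\min\{m_1+m_2,0.95\}$ changes by at most $0.005$.
\begin{enumerate}\setcounter{enumi}{1}
\item Suppose that $m_1(x)\leq0.6$ and $(m_1+m_2)(x)>0.9$. Along the path, $m_2>0.26$ and every other direction apart from the heaviest has mass less than $0.11$. So $E$ preserves a pair of directions. It is virtually cyclic and torsion-free, hence cyclic or trivial.
\item Suppose that $m_1(x)\leq0.6$ and $(m_1+m_2)(x)\leq0.9$. Then the path stays in $U$, so $d(x,\gamma x)<3r/s$. Thus $E$ has a finite generating set of growth rate at most $3r\ent(X,g)/s<\udelta(G)$. It has subexponential growth, so it is elementary.
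\end{enumerate}

\emph{Incident edge groups are elliptic in $S$.} Let $e$ be an edge of $T$ at $v$. The heaviest direction is constant on each component of $\tX-L$. Since $T$ is minimal, there are sites $p$ with $pv_0$ arbitrarily far out in the direction $e$. The points $px_0$ are then arbitrarily far from $L$, and their heaviest direction is $e$. There are finitely many $H$--orbits of components of $\tX-L$. So some component $V$ with heaviest direction $e$ is not within bounded distance of $L$.

The stabilizer of $V$ in $H$ lies in $G_e$ and acts cocompactly on the frontier of $V$. It is infinite because $G$ is one-ended. As $V$ maps to a point of $Z$, this stabilizer fixes a vertex of $S$. It has finite index in $G_e$, so $G_e$ is elliptic.

\emph{The contradiction.} The group $H$ is not elementary, so it fixes no vertex of $S$. Pass to the minimal subtree and collapse edges until the splitting is reduced. Vertex groups remain elementary, and the groups $G_e$ remain elliptic.

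No edge group is $\ZZ^2$ or $BS(1,-1)$. Otherwise $H$ would contain a proper amalgam or an HNN extension of such groups over such a group, and this has cohomological dimension 3~\cite[Lemma~4.2]{BC}. So the edge groups are cyclic or trivial. Refining $T$ at $v$ by this tree gives a splitting of $G$ over cyclic or trivial groups in which $H$ is not elliptic. This is impossible, since $G$ is one-ended and $H$ is rigid. So \eqref{eq:claim} holds.
\end{proof}

\subsection{Metrics on graphs of surfaces}

\begin{proposition}\label{prop:upper}
If $G$ is a one-ended graph of surfaces, then $\omega(G)^2\leq-2\pi\chi(G)$.
\end{proposition}

\begin{proof}
For a closed surface, use a metric of constant curvature. Otherwise insert a cyclic vertex at each boundary component, as in Section~\ref{sec:jsj}. Let $\epsilon>0$ be small and put $L=\epsilon^{-1/2}$. Give each surface a hyperbolic metric with geodesic boundary components of length $\epsilon$. Represent the other vertices by circles of length $\epsilon$, and by fixed flat tori and Klein bottles scaled by $\epsilon$.

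For each edge, attach a cylinder of length $L$ along the two corresponding closed geodesics, with circumference interpolating linearly between their lengths. The cylinders at the surfaces are products. The projection of a cylinder to either end is $\Lambda$--Lipschitz with $\Lambda$ independent of $\epsilon$, and it is 1--Lipschitz at a surface. We obtain an aspherical 2--complex $X_\epsilon$ of area $-2\pi\chi(G)+O(\epsilon^{1/2})$.

Fix $s>1$. It suffices to show that $\ent(X_\epsilon)\leq s$ for small $\epsilon$. Mark a point on each end of each cylinder, and lift these points to the universal cover. Below, $C$ denotes constants independent of $\epsilon$. For a marked point $y$ of a vertex space,
\[ \sum_{y'}e^{-s\,d(y,y')/\Lambda'}\leq C\epsilon^{-2}. \]
Here $y'$ runs over the marked points of that space, $d$ is its intrinsic distance, and $\Lambda'$ is $1$ for a surface and $\Lambda$ otherwise. For flat spaces this is a lattice sum. For a surface it holds because $s>1$ and because, by the collar lemma, the marked points are $\epsilon$--separated in the hyperbolic plane.

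A crossing of a strip that advances by $n$ periods has length at least $\max\{L,\epsilon|n|/C\}$. So the corresponding sum over crossings from a given marked point is at most $C\epsilon^{-1}e^{-L/2}$.

Take a marked point $x_0$, and cut a shortest path from $x_0$ to $\gamma x_0$ at its complete crossings of strips. Project each remaining piece to its vertex space. Move the ends of the pieces to marked points, which costs $O(\epsilon)$ each. Summing over the number $m$ of crossings gives
\[ \sum_{\gamma\in G}e^{-s\,d(x_0,\gamma x_0)}\leq\sum_{m\geq0}(C\epsilon^{-2})^{m+1}\bigl(C\epsilon^{-1}e^{-L/2}\bigr)^m, \]
and the right hand side is finite for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Virtually abelian vertex groups are $\ZZ$, $\ZZ^2$ or $BS(1,-1)$, so (3) implies (2). If (2) holds, then Theorem~\ref{thm:ineq} and Proposition~\ref{prop:upper} give
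\[ -2\pi\chi(G)\leq2\pi b(G)\leq\omega(G)^2\leq-2\pi\chi(G), \]
which is (1).

Suppose that (3) fails. By the hypothesis on subgroups, some vertex that is not a surface vertex has a group of exponential growth. Theorem~\ref{thm:ineq} and Proposition~\ref{prop:rigid} then give
\begin{align*}
\omega(G)^2&\geq2\pi b(G)+\tfrac\pi3\bigl(b(G)-\sigma(G)\bigr),\\
\omega(G)^2&\geq2\pi\sigma(G)+c_1\min\{1,\udelta(G)\}^2.
\end{align*}
Adding six times the first inequality to the second eliminates $\sigma(G)$:
\[ \omega(G)^2\geq2\pi b(G)+\frac{c_1}7\min\{1,\udelta(G)\}^2. \]
This is the stated bound, with $c_0=c_1/7$. Since $b(G)\geq-\chi(G)$, it also shows that (1) fails.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} G.~Arzhantseva and I.~Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. 73 (2006), 109--125.

\bibitem{BS} I.~Babenko and S.~Sabourau, \emph{Minimal volume entropy and fiber growth}, arXiv:2102.04551.

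\bibitem{BP} F.~Balacheff and W.~Pitsch, \emph{Short incompressible graphs and 2-free groups}, arXiv:2304.10924.

\bibitem{BCG} G.~Besson, G.~Courtois and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{Bow} B.~Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. 576 (2004), 11--62.

\bibitem{BC} C.~Bregman and M.~Clay, \emph{Minimal volume entropy of free-by-cyclic groups and 2--dimensional right-angled Artin groups}, arXiv:2008.08504.

\bibitem{DCELU} M.~D'Achille, N.~Curien, N.~Enriquez, R.~Lyons and M.~\"Unel, \emph{Ideal Poisson--Voronoi tessellations on hyperbolic spaces}, arXiv:2303.16831.

\bibitem{DS} M.~Dunwoody and E.~Swenson, \emph{The algebraic torus theorem}, Invent. Math. 140 (2000), 605--637.

\bibitem{Far} F.~T.~Farrell, \emph{The second cohomology group of $G$ with $\ZZ_2G$ coefficients}, Topology 13 (1974), 313--326.

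\bibitem{FMW} M.~Fr\k{a}czyk, S.~Mellick and A.~Wilkens, \emph{Poisson--Voronoi tessellations and fixed price in higher rank}, arXiv:2307.01194.

\bibitem{Gab} D.~Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002), 93--150.

\bibitem{Gro} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. IH\'ES 56 (1982), 5--99.

\bibitem{GL1} V.~Guirardel and G.~Levitt, \emph{Scott and Swarup's regular neighbourhood as a tree of cylinders}, Pacific J. Math. 245 (2010), 79--98; arXiv:0811.2389.

\bibitem{GL2} V.~Guirardel and G.~Levitt, \emph{JSJ decompositions of groups}, Ast\'erisque 395 (2017).

\bibitem{HS} M.~Haulmark and K.~Schreve, \emph{Minimal volume entropy of RAAG's}, preprint (2021).

\bibitem{KN} I.~Kapovich and T.~Nagnibeda, \emph{The Patterson--Sullivan embedding and minimal volume entropy for outer space}, Geom. Funct. Anal. 17 (2007), 1201--1236.

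\bibitem{Kat} A.~Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems 2 (1982), 339--365.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos, \emph{Approximation algorithms for classification problems with pairwise relationships}, J. ACM 49 (2002), 616--639.

\bibitem{Lim} S.~Lim, \emph{Minimal volume entropy for graphs}, Trans. Amer. Math. Soc. 360 (2008), 5089--5100.

\bibitem{LLNR} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky and R.~Rotman, \emph{Filling metric spaces}, Duke Math. J. 171 (2022), 595--632.

\bibitem{Luck} W.~L\"uck, \emph{$L^2$--invariants: theory and applications to geometry and $K$--theory}, Springer, 2002.

\bibitem{Lyo} R.~Lyons, \emph{Determinantal probability measures}, Publ. Math. IH\'ES 98 (2003), 167--212.

\bibitem{McM} C.~McMullen, \emph{Entropy and the clique polynomial}, J. Topol. 8 (2015), 184--212.

\bibitem{MPX} G.~Miller, R.~Peng and S.~C.~Xu, \emph{Parallel graph decompositions using random shifts}, Proc. 25th ACM SPAA (2013), 196--203.

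\bibitem{Pap} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct. Anal. 30 (2020), 574--587.

\bibitem{PT} J.~Peterson and A.~Thom, \emph{Group cocycles and the ring of affiliated operators}, Invent. Math. 185 (2011), 561--592.

\bibitem{RS} E.~Rips and Z.~Sela, \emph{Cyclic splittings of finitely presented groups and the canonical JSJ decomposition}, Ann. of Math. 146 (1997), 53--109.

\bibitem{SS} P.~Scott and G.~Swarup, \emph{Regular neighbourhoods and canonical decompositions for groups}, Ast\'erisque 289 (2003).

\end{thebibliography}

\end{document}
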